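\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}

\begin{document}
\title[]{Quantum evolution and geometric control\\ for sub-Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when the energy of the Schr\"odinger and wave equations of a sub-Laplacian leaves a region as fast as it does for a Laplacian. We show that this can happen in every step, which contradicts the published statement that subelliptic wave equations are never observable. For step-two distributions with at most one abnormal direction per covector, such as even-contact distributions, we prove that it happens if and only if the geometric control condition holds, and we give an explicit criterion for this condition. Finally, we construct a sub-Laplacian for which the geometric control condition holds while neither equation is observable in any time.
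\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold with a smooth positive density $dx$. Let $X_1,\dots,X_N$ be smooth real vector fields which, together with their iterated brackets, span every tangent space. They define the sub-Laplacian
$$
\Delta=-\sum_{j=1}^N X_j^*X_j .
$$
Our subject is the time-averaged energy
\begin{equation}\label{eq:density}
\int_0^T\int_M |b(x)|^2\,\big|{\rm e}^{i\frac{t}{2\eps^\aleph}\Delta}\psi^\eps_0(x)\big|^2\,dx\,dt
\end{equation}
seen by a continuous weight $b$, for data oscillating at a small scale $\eps$. In Euclidean space, the energy moves at the time scale $\aleph=-1$. Fermanian Kammerer and Fischer~\cite{FF} showed that, on groups of Heisenberg type, a part of it stays at rest until $\aleph=0$. Is this slowing down common to all sub-Riemannian geometries, and which classical condition decides it?

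We compare the three following properties of $b$. Below, $\|\cdot\|$ is the $L^2$ norm and $\nabla u=(X_ju)_j$.
\begin{itemize}
\item[(GCC)] There are $T,c>0$ such that $\int_0^T|b(\gamma(t))|^2dt\geq c$ for every normal geodesic $\gamma$ of unit speed.
\item[(S)] There are $T,c>0$ such that, for $\aleph=-1$ and $\eps$ small, the quantity~\eqref{eq:density} is at least $c\|\psi_0^\eps\|^2$ for all $\psi_0^\eps$ in the range of ${\bf 1}_{[1/2,2]}(-\eps^2\Delta)$.
\item[(W)] There are $T,C,\Lambda>0$ such that the finite energy solutions of $\partial_t^2u=\Delta u$ with data in the range of ${\bf 1}_{[\Lambda,\infty)}(-\Delta)$ satisfy
\begin{equation}\label{eq:wave}
E(u):=\|\nabla u\|^2+\|\partial_tu\|^2\leq C\int_0^T\|b\,\partial_tu\|^2dt .
\end{equation}
\end{itemize}
For a Riemannian Laplacian they are equivalent, by the theorems of Rauch and Taylor~\cite{RT}, Bardos, Lebeau and Rauch~\cite{BLR}, and Lebeau~\cite{Leb}. Our positive result concerns the following class.
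\begin{itemize}
\item[(H)] The $X_j$ span a proper subbundle $D\subset TM$ of rank $m\geq2$. For every nonzero covector $\rho$ annihilating $D$, the skew-symmetric form $B(\rho)(V,W)=\rho([V,W])$ on $D$ has a kernel of dimension at most one.
\end{itemize}
This class contains the contact and even-contact distributions of every dimension, the fat distributions, and all step-two distributions of rank three. The metric on $D$ is arbitrary. The results of Section~\ref{sec:main} imply the next theorem.

\begin{theorem}\label{thm:intro}
\begin{enumerate}
\item Under {\rm (H)}, the properties {\rm (GCC)}, {\rm (S)} and {\rm (W)} are equivalent.
\item They can all hold while $b$ vanishes on a nonempty open set where $\Delta$ is nowhere elliptic. There are such examples in every step, and on every even-contact distribution.
\item There are a sub-Laplacian on $\T^4$ and a weight $b$ for which {\rm (GCC)} holds, while {\rm (S)} and {\rm (W)} fail and the Schr\"odinger equation is observable in no time.
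\end{enumerate}
\end{theorem}

Two comments are in order. First, Part~(2) was thought to be impossible. The main theorem of Letrouit~\cite{Let}, also stated in the survey~\cite{LetS}, asserts that the wave equation is never observable from a set whose complement has an interior point where some $[X_i,X_j]$ leaves the span of the $X_k$. Theorem~\ref{thm:warped} is an elementary counterexample to this statement. A geodesic with a large covector does spiral with a small radius, as it does in the tangent group. However, when $B(\rho)$ has a kernel, the centre of the spiral is accelerated along this kernel by a force of size one, which the tangent group does not see. This is the mirror force of plasma physics~\cite{Nor}. The conclusion of~\cite{Let} remains true where this force can vanish, in particular on contact manifolds and for structures of Heisenberg type (Proposition~\ref{prop:rest}).

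Secondly, Part~(3) shows that Part~(1) needs a hypothesis. In our example every geodesic is pushed out of the unobserved region in bounded time, whereas a transverse ground state feels a different force and is trapped. The obstruction is of purely quantum origin.

\medskip

Slow propagation in the directions generated by brackets was discovered on the Heisenberg group by Bahouri, G\'erard and Xu~\cite{BGX}. It produces a minimal time of observability for the Schr\"odinger equation on the Grushin cylinder~\cite{BS} and on nilmanifolds of Heisenberg type~\cite{FL}, and a failure in every time for Grushin operators of higher step~\cite{LS}. Lower bounds for variable coefficients are proved in~\cite{BHT}. Propagation along abnormal curves has been studied for the Martinet and Engel models~\cite{CdVL,Ben}. Normal forms close to ours appear in the spectral theory of three-dimensional magnetic fields~\cite{HKRV} and of quasi-contact manifolds~\cite{Sav}. We use the classical method of escape functions~\cite{MRS}; positive commutators were applied to Grushin operators in~\cite{BS,LS}. Part~(3) rests on the known fact that a deformation of a potential well may preserve the classical actions without preserving the eigenvalues (see~\cite{Dor}).

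\medskip

The proof of Theorem~\ref{thm:intro} has three ingredients.
\begin{enumerate}
\item For any sub-Laplacian, a smooth escape function yields (S) and (W) (Theorem~\ref{thm:quantum}).
\item Under (H), the condition (GCC) yields such a function (Theorem~\ref{thm:classical}). The difficulty is that the set of geodesics is not compact, and that the frequencies of the spiralling motion may cross or be resonant.
\item In general, (GCC) may come from an escape function which is not smooth and has no quantum counterpart (Theorem~\ref{thm:counter}).
\end{enumerate}
We do not determine the optimal time in (W), and we leave open whether Part~(1) holds for all structures of step two.

Section~\ref{sec:main} states the main results. Sections~\ref{sec:quantum} and~\ref{sec:classical} prove the quantum and the classical halves of the equivalence, and Section~\ref{sec:examples} contains the examples. Two computations are postponed to the appendices.

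\section{Main results}\label{sec:main}

\subsection{Notation}
We set $P=-\Delta$. This operator has compact resolvent and its kernel consists of the constants. We write
$$
\ell_j(x,\xi)=\langle\xi,X_j(x)\rangle,\qquad p=\sum_j\ell_j^2,\qquad \{f,g\}=H_fg=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g .
$$
The normal geodesics of unit speed are the projections of the integral curves of $H_{p/2}$ in $\{p=1\}$. The characteristic cone is $\Sigma=\{p=0\}\setminus0$. Homogeneous functions are understood to be smooth on $T^*M\setminus0$. Finally,
$$
U=\{b\neq0\},\qquad K=M\setminus U,
$$
and we assume that both sets are nonempty.

\subsection{Escape functions and observability}

\begin{definition}
An {\it escape function} for $b$ is a function $a=\sum_ja_j\ell_j$, with $a_j$ real and homogeneous of degree $0$, such that
\begin{equation}\label{eq:escape}
\{p,a\}+C\chi(x)^2p\geq c\,p\qquad\text{on }T^*M\setminus 0
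\end{equation}
for some $C,c>0$ and some real $\chi\in C_c^\infty(U)$.
\end{definition}

Let $\mathcal N$ be the span of the eigenfunctions of $P$ which vanish on $U$. If the manifold, the density and the vector fields are analytic, then $\mathcal N=\{0\}$ by Bony's theorem~\cite{Bony}.

\begin{theorem}\label{thm:quantum}
For any sub-Laplacian, each of {\rm (S)} and {\rm (W)} implies {\rm (GCC)}. If $b$ admits an escape function, then {\rm (S)} and {\rm (W)} hold and $\mathcal N$ is finite dimensional. In that case:
\begin{itemize}
\item[(i)] for $T$ large, \eqref{eq:wave} holds for all data orthogonal to $\mathcal N$ and to the constants;
\item[(ii)] for every $T>0$, there is $C>0$ such that
\begin{equation}\label{eq:schro}
\|\psi_0\|^2\leq C\int_0^T\|b\,{\rm e}^{it\Delta/2}\psi_0\|^2dt\qquad\text{for all }\psi_0\in\mathcal N^\perp .
\end{equation}
\end{itemize}
\end{theorem}

\subsection{The mirror form and the geometric control condition}\label{sec:mirror}
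Assume (H). In local computations we replace the $X_j$ by an orthonormal frame of $D$, which does not change $p$. Then $\Sigma$ is the submanifold $\{\ell=0\}$, where $\ell=(\ell_1,\dots,\ell_m)$. On $\Sigma$, the form $B$ has matrix $(\{\ell_j,\ell_k\})$. Along $H_{p/2}$ we have $\dot\ell=-B\ell$.

If $m$ is even, $B$ is invertible on $\Sigma$. If $m$ is odd, its kernel is spanned locally by a smooth unit vector $n(\rho)\in D$. The vector field
$$
Y=\sum_jn_jH_{\ell_j}
$$
is then tangent to $\Sigma$. The integral curves of $\pm Y$ are the {\it abnormal extremals}, and their projections to $M$ have unit speed.

Let $\nu$ be a smooth function vanishing on $\Sigma$, with $d\nu=n\cdot d\ell$ along $\Sigma$. Since $Bn=0$, the brackets $\{\ell_k,\nu\}$ vanish on $\Sigma$. Hence $\{p/2,\nu\}$ vanishes to second order on $\Sigma$, and its quadratic part at $\rho\in\Sigma$ is $q_\rho(\ell)$ for a quadratic form $q_\rho$ on $\R^m$.

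\begin{definition}
The {\it mirror form} at $\rho$ is the average
$$
\Phi_\rho(w)=\lim_{T\to\infty}\frac1T\int_0^Tq_\rho\big({\rm e}^{-tB(\rho)}w\big)\,dt,\qquad w\in\R^m .
$$
We call it {\it definite} if its restriction to $n^\perp$ is positive or negative definite.
\end{definition}

Another choice of $\nu$ adds to $q_\rho$ the derivative of a quadratic form along the flow ${\rm e}^{-tB(\rho)}$, which has zero average. So $\Phi_\rho$ is well defined. It is invariant under positive dilations of $\rho$ and changes sign with $n$. By Lemma~\ref{lem:normal}, $\Phi_\rho(w)$ depends only on the component $w^\perp$ of $w$ orthogonal to $n$.

\begin{theorem}\label{thm:classical}
Under {\rm (H)}, the following are equivalent.
\begin{itemize}
\item[(i)] {\rm (GCC)} holds.
\item[(ii)] The rank $m$ is odd and
\begin{itemize}
\item[(a)] $\Phi_\rho$ is definite for every $\rho\in\Sigma$ above $K$,
\item[(b)] no abnormal extremal stays above $K$ for all times in $\R$,
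\item[(c)] no normal geodesic of unit speed stays in $K$ for all times in $\R$.
\end{itemize}
\item[(iii)] $b$ admits an escape function.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:local}
Assume {\rm (H)}, and let $x_0\in M$. If $m$ is odd and $\Phi_\rho$ is definite for all $\rho\in\Sigma$ above $x_0$, then {\rm (GCC)}, {\rm (S)} and {\rm (W)} hold whenever $K$ lies in a small enough neighbourhood of $x_0$. Otherwise, they fail whenever $x_0\in K$.
\end{corollary}

\begin{proof}
For $K=\{x_0\}$, conditions (b) and (c) are automatic. The resulting escape function serves for every weight which does not vanish on the support of $\chi$. Both claims now follow from Theorems~\ref{thm:quantum} and~\ref{thm:classical}.
\end{proof}

\begin{remark}\label{rem:mirror}
\begin{enumerate}
\item If $m=3$, Lemma~\ref{lem:normal} gives $\Phi_\rho(w)=-\frac12(Y\log\|B\|)\,|w^\perp|^2$. For the fields $\partial_j+A_j\partial_z$, $j=1,2,3$, associated with a magnetic potential $A$, condition (a) says that the strength of the magnetic field has nonzero derivative along the field lines.
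\item Multiply the metric by ${\rm e}^{2\phi}$. Then $p$ and $\nu$ become ${\rm e}^{-2\phi}p$ and ${\rm e}^{-\phi}\nu$. Up to a positive factor, $q_\rho(\ell)$ becomes $q_\rho(\ell)-(n\cdot\ell)\sum_k\ell_kX_k\phi+|\ell|^2d\phi(n)$, so $\Phi_\rho(w)$ becomes $\Phi_\rho(w)+d\phi(n)|w^\perp|^2$. For an even-contact distribution, the line $\R n$ depends only on the base point. Taking $d\phi(n)$ large at $x_0$, we reach the first case of Corollary~\ref{cor:local}.
\end{enumerate}
\end{remark}

\subsection{Higher step}
The first statement of this paragraph gives examples in every step. Its second part shows that the threshold of dispersion can be the Euclidean one.

\begin{theorem}\label{thm:warped}
Let $\Delta'$ be any sub-Laplacian on a closed connected manifold $M'$, and set $\Delta=\partial_s^2+f(s)^2\Delta'$ with $f$ smooth and positive.
\begin{enumerate}
\item Let $M=\T\times M'$, or $M=[0,1]\times M'$ with Dirichlet conditions. Assume that $K=I\times M'$, where $I$ is a compact interval away from the boundary on which $f'<0$. Then {\rm (S)}, {\rm (W)} and the conclusions {\rm (i)} and {\rm (ii)} of Theorem~\ref{thm:quantum} hold, and $\mathcal N=\{0\}$. In the Dirichlet case, \eqref{eq:wave} holds for all finite energy data.
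\item Let $M=\R\times M'$, with $f'<0$ everywhere and $f$ bounded together with its derivatives. Let $\psi_0^\eps$ be normalised and in the range of ${\bf 1}_{J}(-\eps^2\Delta)$ for a fixed compact set $J\subset(0,\infty)$. Then \eqref{eq:density} tends to $0$ for every $\aleph>-1$ and every compactly supported~$b$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:counter}
There are a sub-Laplacian on $\T^4$, a weight $b$ satisfying {\rm (GCC)}, and normalised functions $u_k\rightharpoonup0$ such that
$$
b\,u_k=0,\qquad \|(P-\Lambda_k)u_k\|\longrightarrow0,\qquad\Lambda_k\longrightarrow+\infty .
$$
Hence {\rm (S)} and {\rm (W)} fail, and for every $T$ the inequality in~\eqref{eq:schro} fails on every closed subspace of finite codimension.
\end{theorem}

Part (1) of Theorem~\ref{thm:intro} follows from Theorems~\ref{thm:quantum} and~\ref{thm:classical}. Part (2) follows from Theorem~\ref{thm:warped}, with $M'$ a stratified nilmanifold of the required step, and from Remark~\ref{rem:mirror}. Part (3) is Theorem~\ref{thm:counter}.

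\section{Proof of Theorem~\ref{thm:quantum}}\label{sec:quantum}

\subsection{Necessity of the geometric control condition}
Fix a normal geodesic $\gamma$ of unit speed. Its lift to $\{p=1\}$ lies in the elliptic region, where the usual constructions apply. A coherent state at the initial covector satisfies $\|(\eps^2P-1)\psi_0^\eps\|\to0$, so that projecting it by ${\bf 1}_{[1/2,2]}(\eps^2P)$ changes it by $o(1)$. By Egorov's theorem, \eqref{eq:density} with $\aleph=-1$ tends to $\int_0^T|b(\gamma)|^2dt$. Thus (S) implies (GCC).

Likewise, Gaussian beams~\cite{Ral} give solutions of the wave equation of energy one which tend weakly to $0$ and whose energy concentrates on $\gamma$. Removing their frequencies below $\Lambda$ changes them by $o(1)$, so (W) implies (GCC).

\subsection{The commutator estimate}
From now on, $a$ is an escape function.

\begin{lemma}\label{lem:comm}
There is a symmetric pseudodifferential operator $A$ of order one such that, for all smooth $u$,
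\begin{equation}\label{eq:comm}
\|Au\|\leq C(\|\nabla u\|+\|u\|),\qquad
c\|\nabla u\|^2\leq (i[P,A]u,u)+C\|\chi\nabla u\|^2+C\|u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Identify functions with half-densities by means of $dx$. Choose $A$ classical and symmetric, with principal symbol $a$ and zero subprincipal symbol. Since $a=\sum a_j\ell_j$, we have $A=\sum A_jX_j+A_0$ with $A_j$ and $A_0$ of order zero. This gives the first bound.

The symmetric second order operator $Q=i[P,A]+C\sum X_j^*\chi^2X_j-cP$ has zero subprincipal symbol, and its principal symbol is nonnegative by~\eqref{eq:escape}. If $\sum\chi_k^2=1$ is a partition of unity by charts, then $Q=\sum\chi_kQ\chi_k$ modulo order zero. The Weyl symbol of each term is nonnegative modulo order zero. The Fefferman--Phong inequality (\cite{FP}, \cite[Section~18.6]{Hor}) states that such an operator is bounded from below on $L^2$. This is the second bound.
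\end{proof}

\subsection{High frequencies}
Let $\psi(t)={\rm e}^{-i\eps tP/2}\psi_0^\eps$, with $\psi_0^\eps$ normalised and as in (S). We have $\frac d{dt}(A\psi,\psi)=\frac\eps2(i[P,A]\psi,\psi)$ and $(A\psi,\psi)=O(\eps^{-1})$. Since $|\chi|\leq C|b|$, an integration by parts gives
$$
\|\chi\nabla\psi\|^2\leq C\|\chi\psi\|\,(\|P\psi\|+\|\nabla\psi\|)\leq C\eps^{-2}\|b\psi\| .
$$
Integrating~\eqref{eq:comm} and multiplying by $\eps^2$, we get
$$
\frac{cT}2\leq C+C\int_0^T\|b\psi\|\,dt+CT\eps^2,
$$
with constants independent of $T$. For $T$ large, this proves (S).

Let now $u$ solve the wave equation, with data orthogonal to the constants, so that $\|u\|^2\leq CE(u)$. We have $\frac d{dt}{\rm Im}(Au,\partial_tu)=\frac12(i[P,A]u,u)$ and $|(Au,\partial_tu)|\leq CE(u)$. Multiplying the equation by $\bar u$, and then by $\chi^2\bar u$, gives
$$
\int_0^T\|\partial_tu\|^2\leq\int_0^T\|\nabla u\|^2+CE(u),\qquad
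\int_0^T\|\chi\nabla u\|^2\leq C\int_0^T\big(\|\chi\partial_tu\|^2+\|u\|^2\big)+CE(u).
$$
With~\eqref{eq:comm}, we obtain
\begin{equation}\label{eq:weakwave}
(T-C)\,E(u)\leq C\int_0^T\big(\|b\,\partial_tu\|^2+\|u\|^2\big)dt .
\end{equation}
Taking $T$ large, and then $\Lambda$ large, proves (W).

\subsection{All frequencies}
We follow the arguments of~\cite{Leb,BLR}. Fix $T>0$ and set $\psi(t)={\rm e}^{-itP/2}\psi_0$. Choose $\theta,\tilde\theta\in C_c^\infty(0,T)$, with $\theta=1$ on some interval and $\tilde\theta=1$ near the support of $\theta$. Choose $\varphi\in C_c^\infty(1/2,2)$ with $\sum_{j\geq0}\varphi(2^{-j}\lambda)^2=1$ for $\lambda\geq1$. Summing (S) over consecutive time intervals gives, for $j$ large,
$$
\|\varphi(2^{-j}P)\psi_0\|\leq C\|\theta\,b\,\varphi(2^{-j}P)\psi\|_{L^2(\R\times M)} .
$$
Since $P\psi=2i\partial_t\psi$, the function on the right is $\theta\,\varphi(2^{1-j}i\partial_t)(\tilde\theta b\psi)$, up to an error of norm $O(2^{-j})\|\psi_0\|$. Summing the squares over $j\geq j_0$, with $j_0$ large, we get
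\begin{equation}\label{eq:weakschro}
\|\psi_0\|^2\leq C\int_0^T\|b\psi\|^2dt+C\|(1+P)^{-1}\psi_0\|^2 .
\end{equation}

Both equations have the form $\partial_tZ=\mathcal GZ$, with $\mathcal G$ skew-adjoint with compact resolvent. Both \eqref{eq:weakwave} and~\eqref{eq:weakschro} are observability inequalities with remainder $\|(1-\mathcal G)^{-1}Z(0)\|^2$, valid for all $T$ above some $T_0$. Hence the space $\mathcal N_T$ of data whose observation vanishes on $(0,T)$ is finite dimensional for $T>T_0$.

Let $Z(0)\in\mathcal N_T$ and $T_0<T'<T$. For small $t>0$, the quotients $(Z(t)-Z(0))/t$ belong to $\m{N}_{T'}$. They are bounded for the norm of the remainder, hence for every norm on this space. So $Z(0)$ is in the domain of $\mathcal G$, and $\mathcal GZ(0)\in\mathcal N_T$. Therefore $\mathcal N_T$ is spanned by unobserved eigenvectors of $\mathcal G$, that is, by those associated with $\mathcal N$. In particular $\dim\mathcal N<\infty$. On $\mathcal N_T^\perp$, the remainder is removed by compactness. This proves (i) and (ii). \qed

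\section{Proof of Theorem~\ref{thm:classical}}\label{sec:classical}

An escape function is bounded on $\{p=1\}$. Integrating~\eqref{eq:escape} along a geodesic shows that (iii) implies (i). We prove that (i) implies (ii) in Sections~\ref{sec:rest} and~\ref{sec:abn}, and that (ii) implies (iii) in Section~\ref{sec:construction}.

\subsection{A normal form}
The next lemma is proved in Appendix~\ref{app:normal}.

\begin{lemma}\label{lem:normal}
Let $m=2d+1$ and $\rho_0\in\Sigma$. There are symplectic coordinates $(r,\nu,\zeta,y)\in\R^2\times\C^d\times\R^{2k}$ centred at $\rho_0$, with $\nu$ the momentum conjugate to $r$, in which $\Sigma=\{\nu=0,\ \zeta=0\}$ and
\begin{equation}\label{eq:normal}
p=\nu^2+\langle\Omega(r,y)\zeta,\zeta\rangle+O(|(\nu,\zeta)|^3).
\end{equation}
Here $\Omega(r,y)$ is a smooth positive Hermitian matrix which commutes with $\Omega_0=\Omega(0,0)$. For one choice of the sign of $n$, we have $d\nu=n\cdot d\ell$ and $Y=\partial_r$ on $\Sigma$, and
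$$
\Phi_{\rho_0}=-\tfrac12\langle\partial_r\Omega(0,0)\zeta,\zeta\rangle .
$$
\end{lemma}

By homogeneity, an integral curve of $H_{p/2}$ in $\{p=\delta^2\}$, followed for a time $T/\delta$, projects onto a normal geodesic of length $T$. We study such curves near $\Sigma$ as $\delta\to0$. From now on, a dot is the derivative with respect to $\delta$ times the Hamiltonian time.

\subsection{Geodesics at rest}\label{sec:rest}

\begin{proposition}\label{prop:rest}
Let $\rho_0\in\Sigma$ lie above $x_0$. Assume that $B(\rho_0)$ is invertible, or that $m$ is odd and $\Phi_{\rho_0}$ is not definite. Then, for every $T$, there are normal geodesics of unit speed which converge to the constant curve $x_0$ uniformly on $[0,T]$.
\end{proposition}

\begin{proof}
If $B(\rho_0)$ is invertible, $\Sigma$ is symplectic near $\rho_0$. In Darboux coordinates $(\zeta,y)$ with $\Sigma=\{\zeta=0\}$, we have $p\asymp|\zeta|^2$ and $\partial_yp=O(|\zeta|^2)$. Hence $\zeta=O(\delta)$ and $\dot y=O(\delta)$, which proves the claim.

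In the other case we use Lemma~\ref{lem:normal}.

\medskip\noindent{\it Step 1: the rescaled equations.}
Write $\Omega(r,0)=\Omega_0+rG(r)$, and set
$$
Q_r(\zeta)=\langle\Omega(r,0)\zeta,\zeta\rangle,\qquad f_r(\zeta)=\langle G(r)\zeta,\zeta\rangle .
$$
The matrix $G(r)$ is smooth and commutes with $\Omega_0$. In this proof, brackets are taken with respect to $\zeta$ only. Then $Q_r=Q_0+rf_r$ and $\{Q_0,f_r\}=\{Q_r,f_r\}=0$.

Since $f_0=-2\Phi_{\rho_0}$ is not definite, there is $\zeta_0$ with $Q_0(\zeta_0)=1$ and $f_0(\zeta_0)=0$. Start from the point $(0,0,\delta\zeta_0,0)$, where $p=\delta^2(1+O(\delta))$. Stop at time $T$, or earlier if $|r|$ reaches a small fixed number $r_0$. Conservation of $p$ gives $(\nu,\zeta)=O(\delta)$. Moreover $\dot y=O(\delta)$, so that $y=O(\delta)$. By Taylor's formula,
$$
p=\nu^2+Q_r(\zeta)+p_3(r;\nu,\zeta,y)+O(|(\nu,\zeta,y)|^4),
$$
where $p_3$ is a cubic form in $(\nu,\zeta,y)$.

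We now replace $(\nu,\zeta,y)$ by $\delta(\nu,\zeta,y)$. The new variables are bounded, and Hamilton's equations read
\begin{equation}\label{eq:rescaled}
\begin{gathered}
\dot r=\nu+O(\delta),\qquad \dot\nu=-\tfrac12\big(f_r+r\partial_rf_r\big)(\zeta)+O(\delta),\qquad\dot y=O(1),\\
\dot\zeta=\frac1{2\delta}\{Q_r,\zeta\}+\frac12\{p_3,\zeta\}+O(\delta).
\end{gathered}
\end{equation}
Let $F(t)=f_{r(t)}(\zeta(t))$. Since $\{Q_r,f_r\}=0$,
\begin{equation}\label{eq:F}
\dot F=\nu\,\partial_rf_r+\tfrac12\{p_3,f_r\}+O(\delta).
\end{equation}
Thus $r$, $\nu$ and $F$ are uniformly Lipschitz, and they vanish at $t=0$. Along a subsequence, the stopping times converge and these functions converge uniformly. We keep the same letters for the limits. They satisfy almost everywhere
\begin{equation}\label{eq:limit}
\dot r=\nu,\qquad|\dot\nu+F/2|\leq C|r| .
\end{equation}

\medskip\noindent{\it Step 2: the cubic term has no effect where $r\neq0$.}
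On the space of polynomials of degree at most three in $\zeta$, consider the commuting operators $\mathfrak a=\{Q_0,\cdot\}$ and $\mathfrak m_r=\{f_r,\cdot\}$. The first one generates a bounded group, so the space is $\ker\mathfrak a\oplus{\rm ran}\,\mathfrak a$. Both summands are invariant under $\mathfrak m_r$. If $r_0$ is small, $\mathfrak a+r\mathfrak m_r$ is invertible on ${\rm ran}\,\mathfrak a$ for $|r|\leq r_0$. Split $p_3=p'+p''$ accordingly, with $(r,\nu,y)$ as parameters. For $r\neq0$, set
$$
g=\frac1r\,p'+(\mathfrak a+r\mathfrak m_r)^{-1}\mathfrak m_rp'' .
$$
Then $\{Q_r,g\}=(\mathfrak a+r\mathfrak m_r)g=\{f_r,p_3\}$. On a compact time interval where the limit $r$ does not vanish, \eqref{eq:rescaled} and~\eqref{eq:F} give, before passing to the limit,
$$
\frac d{dt}(F+\delta g)=\nu\,\partial_rf_r+O(\delta).
$$
Hence the limit functions satisfy $|\dot F|\leq C|\nu|$ almost everywhere on $\{r\neq0\}$, with $C$ independent of the interval.

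\medskip\noindent{\it Step 3: the set $\{r=0\}$.}
The derivative of a Lipschitz function vanishes almost everywhere on its zero set. By~\eqref{eq:limit}, almost everywhere on $\{r=0\}$ we obtain successively $\nu=0$, $\dot\nu=0$, $F=0$ and $\dot F=0$. So $|\dot F|\leq C|\nu|$ holds almost everywhere. With~\eqref{eq:limit} and Gronwall's lemma, this forces $r=\nu=F=0$ identically.

In particular, for small $\delta$ in the subsequence the curve is not stopped before $T$, and it converges uniformly to $\rho_0$. Its projection has speed $1+O(\delta)$, so a reparametrisation concludes the proof.
\end{proof}

The proof uses (H) only near $\rho_0$. Hence (GCC) fails for any distribution of constant rank, whatever its step, as soon as $B$ is invertible at one covector above $K$.

\subsection{Abnormal curves as limits of geodesics}\label{sec:abn}

\begin{proposition}\label{prop:abn}
If $m$ is odd, the projection of every compact arc of an abnormal extremal is a uniform limit of normal geodesics of unit speed.
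\end{proposition}

\begin{proof}
Consider integral curves in $\{p=\delta^2\}$ whose initial points converge to the origin of the arc, with $\ell/\delta\to n$. In a chart of Lemma~\ref{lem:normal}, rescale $\nu$ and $\zeta$, but not $y$, by $\delta$. We get
$$
\dot y=O(\delta),\quad\dot r=\nu+O(\delta),\quad\dot\nu=O(|\zeta|^2+\delta),\quad\nu^2+\langle\Omega\zeta,\zeta\rangle=1+O(\delta).
$$
Any limit satisfies $|\dot\nu|\leq C(1-\nu^2)$ and $\nu(0)=1$, hence $\nu=1$ at all times. So the curves converge to the integral curve of $Y$, and $\ell/\delta\to n$, as long as this curve stays in the chart. We repeat the argument in finitely many charts covering the arc.
\end{proof}

Assume (GCC). No curve in $K$, defined on the interval $[0,T]$ given by (GCC), can be a uniform limit of geodesics of unit speed. Proposition~\ref{prop:rest} then shows that $m$ is odd and that (a) holds. Proposition~\ref{prop:abn} gives (b), and (c) is clear. Thus (i) implies (ii).

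\subsection{Construction of an escape function}\label{sec:construction}
We use twice a standard observation.

\begin{lemma}\label{lem:flow}
Let $Z$ be a complete vector field on a manifold, $F$ a closed set and $F'\subset F$ a compact set. If no complete orbit through $F'$ is contained in $F$, there is a smooth compactly supported function $\phi$ with $Z\phi\geq0$ near $F$ and $Z\phi>0$ on $F'$.
\end{lemma}

\begin{proof}
For $z\in F'$, choose $\tau\in\R$ with ${\rm e}^{\tau Z}z\notin F$. Let $\kappa\geq0$ be a bump function with $\kappa(z)>0$, whose support is sent off $F$ by ${\rm e}^{\tau Z}$. Then $\phi_z=\int_0^\tau\kappa\circ{\rm e}^{-sZ}ds$ satisfies $Z\phi_z=\kappa-\kappa\circ{\rm e}^{-\tau Z}$. Add finitely many such functions.
\end{proof}

Assume (ii). Let $K_\Sigma$ be the compact subset of $\Sigma/\R_+$ lying above $K$. For a quadratic form $q$ on $\R^m$, denote by $\bar q$ its average under the orthogonal flow ${\rm e}^{-tB(\rho)}$. The generator of this flow on quadratic forms is skew-adjoint, so $\bar q-q$ is the derivative along the flow of some quadratic form. It follows that, if $\{p/2,a\}$ has quadratic part $q$ at $\rho$, we can replace $q$ by $\bar q$ by adding to $a$ a {\it corrector}. By this we mean a quadratic form in $\ell$ whose coefficients are homogeneous of degree $-1$.

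\medskip\noindent{\it Step 1: near the characteristic cone.}
At each point of $K_\Sigma$, choose the sign of $n$ so that $\Phi>0$ on $n^\perp$. With a suitable corrector in $\nu$, the form $q_\rho$ itself is positive on $n^\perp$ at that point, hence nearby. Its average $\Phi_\rho$ is then positive nearby too. So our choice defines smooth fields $n$ and $Y$ on a neighbourhood of $K_\Sigma$ in $\Sigma/\R_+$.

We cut off $Y$ away from $K_\Sigma$. By (b) and Lemma~\ref{lem:flow}, there is a function $\phi$ of degree $0$ with $Y\phi>0$ on $K_\Sigma$. Adding a constant, we may assume that $\phi>0$. Extend $\phi$ and $n$ off $\Sigma$ with degree $0$, and set $\nu=n\cdot\ell$. Then
$$
\{p/2,\phi\nu\}=\phi\,\{p/2,\nu\}+\nu\sum_k\ell_k\{\ell_k,\phi\}
$$
vanishes to second order on $\Sigma$. The average of ${\rm e}^{-tB}w$ is $(n\cdot w)n$. So the average of the quadratic part of this bracket is
$$
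w\longmapsto\phi\,\Phi_\rho(w)+(Y\phi)\,(n\cdot w)^2 ,
$$
which is positive definite on $\R^m$ at every point of $K_\Sigma$.

Near each such point, a corrector thus makes the quadratic part positive definite. We glue these correctors with a partition of unity of degree $0$; the derivatives of the partition contribute only terms which are $O(|\ell|^3)$. After a cut-off of degree $0$, we obtain a function $a_1$ of degree one which vanishes on $\Sigma$ and satisfies
$$
|\{p,a_1\}|\leq Cp\ \text{ everywhere},\qquad\{p,a_1\}\geq cp\ \text{ on }\mathcal W .
$$
Here $\mathcal W$ is an open conic subset of $T^*M\setminus0$ containing all the points of $\Sigma$ above $K$.

\medskip\noindent{\it Step 2: the elliptic region.}
Let $F$ be the part of $\{p=1\}$ lying above $K$. The set $F'=F\setminus\mathcal W$ is compact. By (c), Lemma~\ref{lem:flow} applies to $H_p$. We extend the resulting function to a function $a_2$ of degree one, which vanishes near $\Sigma$. Then $|\{p,a_2\}|\leq Cp$ everywhere. Moreover $\{p,a_2\}\geq0$ above a neighbourhood of $K$, and $\{p,a_2\}>0$ on $F'$.

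For $L$ large, $a=a_1+La_2$ satisfies $\{p,a\}\geq c'p$ above a neighbourhood of $K$, and $|\{p,a\}|\leq C'p$ everywhere. This gives~\eqref{eq:escape}. Finally, $a$ vanishes on $\Sigma$, so it is of the form $\sum a_j\ell_j$. Thus (ii) implies (iii). \qed

\section{Proof of Theorems~\ref{thm:warped} and~\ref{thm:counter}}\label{sec:examples}

\subsection{Warped products}
For a real function $\theta(s)$, let $A=-i(\theta\partial_s+\theta'/2)$. A direct computation gives
\begin{equation}\label{eq:warped}
(i[P,A]u,u)=\int_M\Big(2\theta'|\partial_su|^2-\theta\,(f^2)'\,|\nabla'u|^2-\tfrac12\theta'''|u|^2\Big),
\end{equation}
where $\nabla'$ is the horizontal gradient of $M'$.

For Part (1), choose $\theta$ supported near $I$, with $\theta>0$ and $\theta'>0$ on $I$. Then~\eqref{eq:warped} gives~\eqref{eq:comm}, with $\chi$ equal to $0$ near $K$ and to $1$ outside a small neighbourhood of $K$. The rest of Section~\ref{sec:quantum} uses only~\eqref{eq:comm}. It applies unchanged with Dirichlet conditions, since $A$ is supported away from the boundary, and in that case $P$ has no kernel.

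Finally, expand an eigenfunction vanishing on $U$ in eigenfunctions of $\Delta'$. Each coefficient solves a linear ordinary differential equation in $s$ and vanishes on an interval. Hence $\mathcal N=\{0\}$.

For Part (2), take $\theta=2+\tanh s$ and let $\psi(t)$ be the solution appearing in~\eqref{eq:density}. We have $(A\psi,\psi)=O(\eps^{-1})$. Integrating~\eqref{eq:warped} in time gives, for every real $\chi\in C_c^\infty(M)$,
$$
\int_0^T\|\chi\,\eps\nabla\psi\|^2dt=O(\eps^{\aleph+1}+\eps^2).
$$
Moreover $\|\chi\psi\|^2=\big(\eps\nabla(\chi^2\psi),\eps\nabla(\eps^2P)^{-1}\psi\big)\leq C\|\chi\,\eps\nabla\psi\|+C\eps$. The result follows. \qed

\subsection{The operator of Theorem~\ref{thm:counter}}
Set
$$
v(x,y)=x^4+x^3y+x^2y^2+y^4,\qquad R=(x^2+y^2)^{1/2},
$$
so that $v\asymp R^4$. Denote by $\langle\cdot\rangle$ the expectation in the ground state of $-\hbar^2\partial_s^2+v(s,1)^2$ on $L^2(\R)$. By Lemma~\ref{lem:ground}, we can fix $\hbar>0$ such that
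$$
\alpha:=-\frac{\langle\partial_xv(\cdot,1)\rangle}{\langle v(\cdot,1)^2\rangle}>0 .
$$
Define
$$
V(r,x,y)=(1+\alpha r+\mu r^2)\,v^2+r\,y^5\,\partial_xv .
$$
For small $r$, this is a positive definite form of degree eight in $(x,y)$. Let $e(r)$ be the lowest eigenvalue of $-\hbar^2\partial_s^2+V(r,s,1)$. By perturbation theory, $e'(0)=0$, and $e''(0)$ equals $2\mu\langle v^2\rangle$ plus a number independent of $\mu$. We fix $\mu$ so that $e$ has a strict local minimum at $0$.

Nonnegative binary forms are sums of squares. Applying this to $v^2$ minus a small multiple of $\sum_i(x^iy^{4-i})^2$, we see that $v^2$ is a positive definite quadratic form in the five monomials $x^iy^{4-i}$. The same holds for $V$ when $r$ is small, with a matrix depending smoothly on $r$. Its square root gives $V=\sum_{j=1}^5q_j^2$, where the $q_j$ are smooth in $r$ and form a basis of the quartic forms in $(x,y)$.

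For $(r,x,y)$ near the origin and $z\in\T=\R/2\pi\mathbb Z$, we take the Lebesgue density and the vector fields
$$
\partial_r,\qquad\partial_x,\qquad{\rm e}^{\beta r}R^6\partial_y,\qquad q_1\partial_z,\ \dots,\ q_5\partial_z .
$$
Brackets with $\partial_x$ show that they satisfy H\"ormander's condition. We shall choose $\beta$ large, and then $r_0$ small. Let $\mathcal B=\{|r|,|x|,|y|\leq2r_0\}\times\T$. We extend the structure to $\T^4$ by multiplying these fields by a cut-off $\kappa$ equal to $1$ near $\mathcal B$, and by adding the coordinate fields multiplied by $1-\kappa$. We take for $b$ a continuous function whose zero set is $K=\{|r|,|x|,|y|\leq r_0\}\times\T$.

\subsection{All geodesics escape}
Let $(\nu,\xi,\eta,\lambda)$ be dual to $(r,x,y,z)$. Above $\mathcal B$,
$$
p=\nu^2+\xi^2+w+\lambda^2V,\qquad w={\rm e}^{2\beta r}R^{12}\eta^2,
$$
and $\lambda$ is conserved. Set
$$
g=\frac\lambda2\,y^5\arctan\frac{\xi}{\lambda v},
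$$
with $g=0$ if $\lambda=0$ or $R=0$. We have
$$
|g|\leq C|\lambda|R^5,\qquad|\partial_\xi g|\leq CR,\qquad|\partial_xg|+|\partial_yg|\leq C|\lambda|R^4 .
$$
In particular, $g$ is $C^1$ for each fixed $\lambda$. A direct computation gives the key identity
$$
2\xi\,\partial_xg-\lambda^2\partial_x(v^2)\,\partial_\xi g=-\lambda^2y^5\partial_xv .
$$
We also have $|\partial_xw|\leq12w/R$, $\partial_x(V-v^2)=O(|r|R^7)$ and $|H_py|\leq2{\rm e}^{\beta r}R^6\sqrt w$. Therefore, above $\mathcal B$,
\begin{align*}
H_p(-\nu)&=2\beta w+\alpha\lambda^2v^2+\lambda^2y^5\partial_xv+o(1)\,p,\\
H_pg&\geq-\lambda^2y^5\partial_xv-C_0w+o(1)\,p,\\
H_p(x\xi)&\geq2\xi^2-12w-C_0\lambda^2v^2,\\
H_p(r\nu)&=2\nu^2+o(1)\,p .
\end{align*}
Here $C_0$ is independent of $\beta$, and $o(1)$ tends to $0$ with $r_0$, uniformly in the covector, for fixed $\beta$. Let
$$
a=-\nu+g+\frac{\alpha}{2C_0}\,x\xi+r\nu .
$$
Choosing $\beta$ large and then $r_0$ small, we obtain $H_pa\geq cp$ and $|a|\leq C\sqrt p$ above $\mathcal B$. So every geodesic of unit speed leaves $\mathcal B$ within a bounded time. It then spends a definite time in a fixed compact subset of $U$. This proves (GCC).

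\subsection{A trapped quantum state}
We may assume that $e(r)>e(0)$ for $0<|r|\leq r_0$. Let $\eps\to0$ along a sequence for which $\lambda=\hbar^{-1}\eps^{-5}$ is an integer. Let $\psi^\eps(r,s)$ be the normalised ground state of
$$
\mathcal H_\eps=-\hbar^2\eps^2\partial_r^2-\hbar^2\partial_s^2+V(r,s,1)
$$
on $(-r_0,r_0)\times\R$ with Dirichlet conditions, and let $E_\eps$ be its eigenvalue. We have $\mathcal H_\eps\geq-\hbar^2\eps^2\partial_r^2+e(r)$. Together with a test function concentrated near $r=0$, this gives $E_\eps\to e(0)$. Moreover $V(r,s,1)\geq c(1+s^8)$.

Agmon estimates follow from these two lower bounds, with weights depending respectively on $r$ and on $s$. They show that $\psi^\eps$ and $\eps\partial_r\psi^\eps$ are $O({\rm e}^{-c/\eps})$ in $L^2(|r|\geq r_0/2)$, and that ${\rm e}^{|s|}\psi^\eps$ and ${\rm e}^{|s|}\partial_s\psi^\eps$ are bounded in $L^2$.

Take $\chi\in C_c^\infty(-r_0,r_0)$ equal to $1$ on $[-r_0/2,r_0/2]$, and set
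$$
u^\eps=\chi(r)\,\chi(x)\,\psi^\eps\Big(r,\frac x\eps\Big)\,\chi\Big(\frac{y-\eps}{\eps^4}\Big)\,{\rm e}^{i\lambda z}.
$$
This function is supported in $K$. With $x=\eps s$, the homogeneity of $V$ gives
$$
Pu^\eps=\Big((\hbar\eps)^{-2}\mathcal H_\eps+\lambda^2\big(V(r,x,y)-V(r,x,\eps)\big)-{\rm e}^{2\beta r}\partial_yR^{12}\partial_y\Big)u^\eps .
$$
On the support of $u^\eps$, we have $|y-\eps|\leq\eps^4$ and $R\leq C\eps(1+|s|)$. So the second term is a multiplication by $O\big(\eps(1+|s|)^7\big)$. The third term contributes $O(\eps^4)\|u^\eps\|$. The commutator of the first term with $\chi(r)\chi(x)$ is exponentially small. Hence
$$
\big\|\big(P-(\hbar\eps)^{-2}E_\eps\big)u^\eps\big\|=O(\eps)\,\|u^\eps\| .
$$

After normalisation, these are the functions $u_k$ of the statement. They tend weakly to $0$ because $\lambda\to\infty$. By Duhamel's formula, on bounded time intervals ${\rm e}^{-it\Lambda_k/2}u_k$ is within $o(1)$ of a solution of the Schr\"odinger equation. Likewise, $\Lambda_k^{-1/2}{\rm e}^{-it\sqrt{\Lambda_k}}u_k$ is within $o(1)$, in energy norm, of a solution of the wave equation. Both vanish on $U$. Finally, $u_k$ changes by $o(1)$ when it is projected by ${\bf 1}_{[1/2,2]}(P/\Lambda_k)$, or onto a closed subspace of finite codimension. This proves Theorem~\ref{thm:counter}. \qed

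\appendix

\section{Proof of Lemma~\ref{lem:normal}}\label{app:normal}

The symplectic orthogonal of $T\Sigma$ is spanned by the $H_{\ell_j}$. So the symplectic form $\sigma$, restricted to $\Sigma$, has the one-dimensional kernel $\R Y$. The Darboux theorem for submanifolds of constant rank~\cite[Theorem~21.2.4]{Hor} gives symplectic coordinates $(r,\nu,\zeta,y)$ with $\Sigma=\{\nu=0,\zeta=0\}$. Write $O_j=O(|(\nu,\zeta)|^j)$. Completing the square,
$$
p=\alpha^2\nu^2+Q(\zeta+\nu\beta)+O_3,
$$
where the number $\alpha>0$, the vector $\beta$ and the positive definite form $Q$ depend smoothly on $(r,y)$. We make three symplectic changes of variables.

First, the time-one flow of the Hamiltonian $\pm\nu\,\sigma(\beta,\zeta)$ changes $\zeta$ into $\zeta+\nu\beta+O_2$. It changes $r$ by $O_1$, and $(\nu,y)$ by $O_2$. This reduces us to $\beta=0$.

Secondly, after a linear scaling, we have $\alpha(0,0)=1$. The isotopy $r\mapsto(1-t)r+t\int_0^r\alpha(r',y)^{-1}dr'$ of $\Sigma$ is generated by a vector field $g_t(r,y)\partial_r$. The flow of the Hamiltonian $\nu g_t$ extends it, fixes $\zeta$, changes $y$ by $O_1$, and changes $\nu$ into $\alpha\nu+O_2$. This reduces us to $\alpha=1$.

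Thirdly, the polar decomposition of $\sigma$ with respect to $Q$ gives a complex structure on the $\zeta$-space. It is compatible with $\sigma$, preserves $Q$, and depends smoothly on $(r,y)$. For this structure, $Q$ is a Hermitian form. Group its eigenvalues according to the distinct eigenvalues at $(r,y)=0$. The corresponding spectral subspaces are smooth, and we choose smooth unitary frames in them. This gives a smooth family of symplectic matrices which reduces $Q$ to $\langle\Omega\zeta,\zeta\rangle$, with $\Omega$ block diagonal and $\Omega_0$ scalar on each block.

After a constant linear change, this family is the identity at the origin, so it has a smooth logarithm. Modulo $O_3$, it is then realised by the time-one flow of a Hamiltonian which is quadratic in $\zeta$, with coefficients depending on $(r,y)$. This flow fixes $r$ and changes $(\nu,y)$ by $O_2$. We obtain~\eqref{eq:normal}.

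On $\Sigma$, the field $H_\nu=\partial_r$ spans the kernel of $\sigma|_\Sigma$, so $d\nu$ is a multiple of $n\cdot d\ell$. Comparing~\eqref{eq:normal} with $p=|\ell|^2$ shows that the multiple is $\pm1$. Finally, the quadratic part of $\{p/2,\nu\}=-\frac12\partial_rp$ at $\rho_0$ is $-\frac12\langle\partial_r\Omega(0,0)\zeta,\zeta\rangle$. It is equal to its own average, because $\partial_r\Omega$ commutes with $\Omega_0$. \qed

\section{The ground state of an asymmetric well}

\begin{lemma}\label{lem:ground}
Let $v(s)=1+s^2+s^3+s^4$, and let $\psi$ be the normalised real ground state of $-\hbar^2\partial_s^2+v^2$. Then, as $\hbar\to0$,
$$
\int_\R v'\,\psi^2\,ds=-\frac{\hbar^2}2+o(\hbar^2).
$$
\end{lemma}

\begin{proof}
Let $E$ be the eigenvalue and $\varrho=\psi^2$. The function $v$ attains its minimum $1$ only at $0$. So $E\to1$ and $\varrho\,ds$ converges to the Dirac mass at $0$. The density satisfies $\hbar^2\varrho'''=4(v^2-E)\varrho'+4vv'\varrho$. Hence, for a smooth function $\phi$ with bounded derivatives,
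$$
\int\big(2(v^2-E)\phi'+2vv'\phi\big)\varrho\,ds=\frac{\hbar^2}2\int\phi'''\varrho\,ds .
$$
The function $k(t)={\rm arccosh}(t)/(2\sqrt{t^2-1})$ extends analytically to $(-1,\infty)$ and solves $2(t^2-1)k'+2tk=1$. This equation gives $k(1)=1/2$ and $k'(1)=-1/6$. Take $\phi=E^{-1/2}k(v/\sqrt E)$. The integrand on the left is then $v'\varrho$. The derivatives of $\phi$ are bounded uniformly for $E$ near $1$, and $\phi'''(0)\to k'(1)v'''(0)=-1$. The lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGX} H. Bahouri, P. G\'erard and C.-J. Xu, Espaces de Besov et estimations de Strichartz g\'en\'eralis\'ees sur le groupe de Heisenberg, {\it J. Anal. Math.} 82 (2000).

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, {\it SIAM J. Control Optim.} 30 (1992).

\bibitem{Ben} L. Benedetto, Quantum-classical correspondence and obstruction to dispersion on the Engel group, arXiv:2408.16407.

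\bibitem{Bony} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, {\it Ann. Inst. Fourier} 19 (1969).

\bibitem{BHT} V. Boulard, A. Hayat and E. Tr\'elat, Minimal time for heat observability on almost-Riemannian surfaces, arXiv:2610.16568.

\bibitem{BS} N. Burq and C. Sun, Time optimal observability for Grushin Schr\"odinger equation, {\it Anal. PDE} 15 (2022).

\bibitem{CdVL} Y. Colin de Verdi\`ere and C. Letrouit, Propagation of well-prepared states along Martinet singular geodesics, {\it J. Spectr. Theory} 12 (2022).

\bibitem{Dor} J. Dorignac, On the quantum spectrum of isochronous potentials, {\it J. Phys. A} 38 (2005).

\bibitem{FP} C. Fefferman and D. H. Phong, On positivity of pseudo-differential operators, {\it Proc. Nat. Acad. Sci. USA} 75 (1978).

\bibitem{FF} C. Fermanian Kammerer and V. Fischer, Quantum evolution and sub-Laplacian operators on groups of Heisenberg type, {\it J. Spectr. Theory} 11 (2021).

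\bibitem{FL} C. Fermanian Kammerer and C. Letrouit, Observability and controllability for the Schr\"odinger equation on quotients of groups of Heisenberg type, {\it J. \'Ec. polytech. Math.} 8 (2021).

\bibitem{HKRV} B. Helffer, Y. Kordyukov, N. Raymond and S. V\~u Ng\d{o}c, Magnetic wells in dimension three, {\it Anal. PDE} 9 (2016).

\bibitem{Hor} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{Leb} G. Lebeau, Contr\^ole de l'\'equation de Schr\"odinger, {\it J. Math. Pures Appl.} 71 (1992).

\bibitem{Let} C. Letrouit, Subelliptic wave equations are never observable, {\it Anal. PDE} 16 (2023), arXiv:2002.01259.

\bibitem{LetS} C. Letrouit, Exact observability properties of subelliptic wave and Schr\"odinger equations, {\it S\'emin. Th\'eor. Spectr. G\'eom.} 36 (2019--2021), arXiv:2101.05489.

\bibitem{LS} C. Letrouit and C. Sun, Observability of Baouendi-Grushin-type equations through resolvent estimates, arXiv:2010.05540.

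\bibitem{MRS} C. Morawetz, J. Ralston and W. Strauss, Decay of solutions of the wave equation outside nontrapping obstacles, {\it Comm. Pure Appl. Math.} 30 (1977).

\bibitem{Nor} T. G. Northrop, {\it The Adiabatic Motion of Charged Particles}, Interscience, 1963.

\bibitem{Ral} J. Ralston, Gaussian beams and the propagation of singularities, in {\it Studies in Partial Differential Equations}, MAA Stud. Math. 23, 1982.

\bibitem{RT} J. Rauch and M. Taylor, Exponential decay of solutions to hyperbolic equations in bounded domains, {\it Indiana Univ. Math. J.} 24 (1974).

\bibitem{Sav} N. Savale, Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case, arXiv preprint, 2019.

\end{thebibliography}

\end{document}
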